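\documentclass[11pt,a4paper]{amsart}

\usepackage{amssymb,amsmath,hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{exm}[thm]{Example}
\newtheorem{dfn}[thm]{Definition}
\numberwithin{equation}{section}
\numberwithin{table}{section}

\newcommand{\N}{\mathbb{N}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\mcF}{\mathcal{F}}
\newcommand{\mcY}{\mathcal{Y}}
\newcommand{\mfn}{\mathfrak{n}}
\newcommand{\sab}{\sigma^{\mathrm{ab}}}
\newcommand{\gen}[1]{\langle #1\rangle}
\newcommand{\nm}[1]{\lVert #1\rVert}
\renewcommand{\epsilon}{\varepsilon}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Alt}{Alt}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Transitive groups and subgroups of classical groups]{Counting
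transitive groups and subgroups of classical groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the symmetric group of degree $n$ has at most
$2^{O(n^2/\log n)}$ transitive subgroups. This improves the bound
$2^{O(n^2/\sqrt{\log n})}$ of Lucchini, Menegazzo, and Morigi and matches
Pyber's lower bound for powers of two. We also show that the number of
subgroups of any finite group $G$ agrees, up to a factor
$|G|^{o(\log|G|)}$, with the largest number of subgroups of an abelian
section of~$G$. It follows that a finite simple classical group $G$ of large
rank in characteristic $p$ has $|G|^{(1/64+o(1))\log_p|G|}$ subgroups.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}\tableofcontents

\section{Introduction}

\subsection{Setup}
We estimate the number $\sigma(G)$ of subgroups of a finite group~$G$ and
the number $\tr(n)$ of transitive subgroups of the symmetric
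group~$\Sym(n)$. Lower bounds for such numbers usually come from
\emph{abelian sections}, that is, abelian quotients of subgroups. Putting
\[
 \sab(G)=\max\{\sigma(A)\mid A\text{ an abelian section of }G\},
\]
we clearly have $\sab(G)\leq\sigma(G)$. Upper bounds usually come from
counting generating sets, and the two often fail to meet.

Transitive groups are a case in point. There are positive constants $c$ and
$c'$ such that
\begin{equation}\label{eq:gap}
 2^{c\,n^2/\log n}\leq \tr(n)\leq 2^{c'n^2/\sqrt{\log n}}.
\end{equation}
The lower bound holds when $n$ is a large power of two and is due to Pyber
\cite{PyberPerm}. The upper bound holds for all $n\geq2$ and is due to
Lucchini, Menegazzo, and Morigi \cite{LMM}. It is the bound quoted in
\cite[Sec.~1]{RDT}, and to our knowledge the problem of finding the correct
order of the exponent has remained open.

There is a similar gap for a finite simple classical group $G$ of large rank
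$r$ over a field of order~$p^f$. Kassabov, Tyburski, and Wilson \cite{KTW}
showed that $\log_p\sigma(G)$ has order of magnitude $r^4f^2$. They give the
constant $1/64$ in type~$A$. For the other classical types they leave it
between $1/64$ and~$1/4$.

\subsection{Main results}
In Theorem~\ref{thm:transitive} we close the gap in \eqref{eq:gap} by proving
that
\[
 \tr(n)\leq 2^{O(n^2/\log n)}.
\]
Hence there are $2^{\Theta(n^2/\log n)}$ transitive groups of degree at
most~$n$, up to permutation isomorphism; see Corollary~\ref{cor:transitive}.

Our second result concerns arbitrary finite groups. In
Theorem~\ref{thm:sections} we show that
\[
 \sab(G)\leq\sigma(G)\leq |G|^{o(\log|G|)}\,\sab(G)
 \qquad\text{as }|G|\to\infty.
\]
For $p$-groups the logarithm may be taken to base $p$, uniformly in~$p$. In
Theorem~\ref{thm:classical} we deduce that the finite simple classical groups
$G$ in characteristic $p$ satisfy
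\[
 \log_p\sigma(G)=\left(\tfrac1{64}+o(1)\right)(\log_p|G|)^2
\]
as the rank tends to infinity, uniformly in the field. The constant in front
of $r^4f^2$ is therefore $1/16$ for the symplectic and orthogonal groups. For
the unitary groups of dimension $r+1$ it is $1/64$, as for the linear groups.

Our method shares two elementary counting steps (Lemmas~\ref{lem:abelian}
and~\ref{lem:lifts}) with the computation of the subgroup zeta functions of free
class-$2$-nilpotent groups by Siconolfi, Vantomme, and Voll \cite{SVV}, which
builds on work of Grunewald, Segal, and Smith \cite{GSS}. There a subgroup is
cut into two layers: its image in the abelianization and its intersection with
the derived group. Once the lower layer is known to absorb the commutators of
the upper one, the rest of the count is abelian. The layers are enumerated by
Birkhoff's formula, and the ways of gluing them by a group of homomorphisms.
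The subgroups \emph{without overlap} of \cite[Sec.~5.1]{SVV} are those which
contain a power of the derived group that already holds all their commutators.
It is suggested there that most subgroups are of this kind.

A general finite group has no distinguished subgroup that could absorb
commutators. We construct a substitute inside each subgroup to be counted,
from so few elements that we can afford to record it; see
Lemma~\ref{lem:saturation}. What remains is again a count in abelian layers.

\subsection{Related work}
Borovik, Pyber, and Shalev \cite{BPS} proved the general bound
$\sigma(G)\leq|G|^{(1/4+o(1))\log|G|}$, which is attained by elementary
abelian $2$-groups. Roney-Dougal and Tracey \cite{RDT} proved Pyber's
conjecture \cite{PyberAnnals} that $\sigma(\Sym(n))=2^{n^2/16+o(n^2)}$.
Theorem~\ref{thm:classical} is the counterpart of their result for the
classical groups. A reduction to abelian groups also underlies the count of
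congruence subgroups by Goldfeld, Lubotzky, and Pyber~\cite{GLP}.

To record a small part of an object that confines the rest is the strategy of
the container method in combinatorics \cite{KW,BMS}. Subgroups with few
generators play a comparable role in Sims's enumeration of $p$-groups
\cite{Sims}. The origins of individual lemmas are given where they occur.

\subsection{Organization and notation}
Section~\ref{sec:prelim} contains elementary counting lemmas and the results
that we quote. Transitive groups are counted in Section~\ref{sec:transitive}.
Section~\ref{sec:sections}, which is independent of
Section~\ref{sec:transitive}, compares $\sigma$ with~$\sab$. The classical
groups are treated in Section~\ref{sec:classical}.

All groups are finite, except in Remark~\ref{rem:hom}. We write
$K^x=x^{-1}Kx$, and $h^W$ for the $W$-conjugacy class of~$h$. Logarithms
without a subscript are to base~$2$. The constants implied by $O(\cdot)$ are
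absolute. Further notation is listed in Table~\ref{tab:notation}.

\begin{table}[ht]
\begin{tabular}{lll}
Notation & Meaning & Location\\ \hline
$d(G)$ & least number of generators of $G$ & Section~\ref{subsec:lifts}\\
$\nm{H:K}$, $\nm{H}$ & $\log_b|H:K|$, $\log_b|H|$
 & Section~\ref{subsec:saturated}\\
$X_j$ & chief factor of a primitive group $R$ & Section~\ref{subsec:layers}\\
$2^{\alpha(R)}$ & product of the orders of the abelian $X_j$
 & Section~\ref{subsec:layers}\\
$L^{[j]}$ & $j$-th layer of a subgroup $L\leq R\wr S$
 & Definition~\ref{dfn:layer}
\end{tabular}
\medskip
\caption{Notation.}\label{tab:notation}
\end{table}

\section{Preliminaries}\label{sec:prelim}

\subsection{Subgroups of abelian $p$-groups}
Let $A$ be an abelian $p$-group of type $\lambda$, and write $\lambda'$ for
the conjugate partition. By Birkhoff's formula (see \cite{Butler}), the number
of subgroups of $A$ of type $\mu\leq\lambda$ is
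\begin{equation}\label{eq:birkhoff}
 \prod_{k\geq1}p^{\mu_k'(\lambda_k'-\mu_k')}
 \binom{\lambda_k'-\mu_{k+1}'}{\mu_k'-\mu_{k+1}'}_{p^{-1}}.
\end{equation}

\begin{lem}\label{lem:abelian}
If $|A|=p^a$, then
\[
 \sum_{k}\left\lfloor(\lambda_k')^2/4\right\rfloor\leq\log_p\sigma(A)
 \leq\sum_k(\lambda_k')^2/4+3a\leq a^2/4+3a.
\]
\end{lem}

\begin{proof}
Each Gaussian binomial in \eqref{eq:birkhoff} lies between $1$ and
$\prod_{i\geq1}(1-2^{-i})^{-1}<p^2$. At most $a$ factors are non-trivial, and
there are at most $2^a$ types~$\mu$. This gives the upper bound. For the lower
bound take $\mu_k'=\lfloor\lambda_k'/2\rfloor$.
\end{proof}

\subsection{Lifting subgroups}\label{subsec:lifts}
Let $d(G)$ be the least number of generators of~$G$.

\begin{lem}\label{lem:lifts}
Let $Z\trianglelefteq E$. At most $\sigma(Z)|Z|^{d(E/Z)}$ subgroups $H$ of $E$
satisfy $HZ=E$.
\end{lem}

\begin{proof}
Such a subgroup is generated by $H\cap Z$ and lifts of a fixed generating set
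of~$E/Z$.
\end{proof}

\begin{rem}\label{rem:hom}
If $Z$ is central and $H\cap Z$ is prescribed, then the subgroups in question,
if there are any, form a torsor under $\Hom(E/Z,Z/(H\cap Z))$. This is the
gluing factor in \cite[Lemma~6.1]{GSS} and \cite[Sec.~4.2]{SVV}. In
Proposition~\ref{pro:cosets} a space of fixed points takes its place.
\end{rem}

\subsection{Saturated subgroups}\label{subsec:saturated}
We measure indices on one of two scales. Either $b=2$, or all groups under
discussion are $p$-groups and $b=p$. For $K\leq H$ put
$\nm{H:K}=\log_b|H:K|$ and $\nm{H}=\log_b|H|$. Both scales have the following
properties.
\begin{enumerate}
\item[(S1)] If $K<H$, then $\nm{H:K}\geq1$. Hence $H$ is always generated by
$K$ and at most $\nm{H:K}$ further elements.
\item[(S2)] For $C\in\N$, an index that does not exceed $b^C$ takes one of at
most $2^C$ values.
\end{enumerate}

\begin{dfn}
Let $C>0$. A subgroup $K$ of $H$ is \emph{$C$-saturated in $H$} if
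\[
 \nm{\gen{K,x_1,\dots,x_t}:K}\leq Ct
 \qquad\text{for all }t\in\N\text{ and }x_1,\dots,x_t\in H.
\]
\end{dfn}

\begin{exm}
If $H$ is a $p$-group and $K$ contains all its commutators and $p$-th powers,
then $K$ is $1$-saturated for $b=p$.
\end{exm}

\begin{lem}\label{lem:saturation}
Let $C>0$.
\begin{enumerate}
\item Every $K_0\leq H$ lies in a $C$-saturated subgroup
$K=\gen{K_0,y_1,\dots,y_u}$ of $H$ with $Cu\leq\nm{K:K_0}$.
\item If $K$ is $C$-saturated in $H$, then $\nm{L:L\cap K^x}\leq C$ for all
$L\leq K$ and $x\in H$.
\end{enumerate}
\end{lem}

\begin{proof}
For (1), choose $u\geq0$ and $y_1,\dots,y_u\in H$ to maximize
$\nm{\gen{K_0,y_1,\dots,y_u}}-Cu$. For (2), note that $L$ and $K^x$ lie in
$\gen{K,x}$, so that $|L:L\cap K^x|\leq|\gen{K,x}:K^x|\leq b^C$.
\end{proof}

\subsection{Quoted results}\label{subsec:quoted}
We use the following theorems. The first four rest on the classification of
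finite simple groups.
\begin{enumerate}
\item[(Q1)] A transitive group of degree $n\geq2$ is generated by
$O(n/\sqrt{\log n})$ elements \cite{LMM}.
\item[(Q2)] A primitive group of degree $r$ that does not contain $\Alt(r)$
has order less than $50r^{\sqrt r}$ \cite[Cor.~1.1]{Maroti}.
\item[(Q3)] A finite completely reducible subgroup of $\GL_n(k)$, where $k$ is
a field, is generated by $\lfloor3n/2\rfloor$ elements \cite{KR}.
\item[(Q4)] Every finite simple group is generated by two elements \cite{AG}.
\item[(Q5)] If $N\trianglelefteq G$ and $d\geq d(G)$, then every generating
$d$-tuple of $G/N$ lifts to a generating $d$-tuple of $G$ \cite{Gaschuetz}.
\item[(Q6)] An antichain in $\{0,\dots,p-1\}^k$, ordered componentwise, has
$O(p^{k-1}/\sqrt k)$ elements, for all $p\geq2$ and $k\geq1$; see
\cite[Chaps.~3 and~4]{Anderson}.
\item[(Q7)] Let $Y$ be non-abelian and simple. A subgroup of $Y^a$ that
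projects onto every factor is a direct product of full diagonal subgroups of
disjoint subproducts \cite{Scott}.
\end{enumerate}

\begin{lem}\label{lem:subdirect}
A subgroup $U$ as in \textup{(Q7)} is its own normalizer in $Y^a$, and
$d(U)\leq3+\log a$.
\end{lem}

\begin{proof}
For the first claim we may assume that $U$ is a full diagonal subgroup. An
element normalizing $U$ may be multiplied by an element of $U$ so that its
first coordinate becomes trivial. It then centralizes $U$, so it is trivial.

For the second claim, write $U\cong Y^{a'}$ with $a'\leq a$ and
$Y=\gen{x,y}$, and number the factors in binary. Take $(x,\dots,x)$ and
$(y,\dots,y)$. For each binary digit, take also the element with entry $x$
where that digit is $1$ and trivial entry elsewhere. By (Q7) these
$2+\lceil\log a'\rceil$ elements generate~$Y^{a'}$.
\end{proof}

\section{The number of transitive groups}\label{sec:transitive}

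This section leads up to Theorem~\ref{thm:transitive}. Throughout it, $b=2$.

\subsection{Overview of the proof of Theorem~\ref{thm:transitive}}
A transitive group $G$ of degree $n$ has $O(n/\sqrt{\log n})$ generators. A
price of $O(n)$ bits for each of them accounts for the upper bound
in~\eqref{eq:gap}. We lower the price to $O(n/\sqrt{\log n})$ bits.

To this end we embed $G$ in a wreath product and record a transitive subgroup
$K_0$ with very few generators (Lemma~\ref{lem:start}). We then record a
saturated subgroup $K\geq K_0$ of~$G$, at a cost of $O(n^2/\log n)$ bits. For
each $x\in G$, some subgroup $T$ of small index in $K_0$ lies in~$K^x$. Now
lift $x$ through an abelian layer of the wreath product. The commutators of
$T$ with the difference of two possible lifts are absorbed by $K^x$, so the
lifts are parametrized by fixed points of $T$ on a quotient of the layer
(Proposition~\ref{pro:cosets}). There are few such fixed points because $T$
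has long orbits (Lemma~\ref{lem:fixed}).

\subsection{Trivial sections of induced modules}
The next lemma is a form of the estimates for induced modules in
\cite{BKR,LMM}. We include a proof along the lines of those papers.

\begin{lem}\label{lem:fixed}
Let $M=M_1\oplus\dots\oplus M_m$ be a finite $\F_pT$-module, where $T$
permutes the subspaces $M_i$ in orbits of length at least $\ell\geq2$. Then
every section of $M$ on which $T$ acts trivially has dimension
$O(\dim M/\sqrt{\log\ell})$.
\end{lem}

\begin{proof}
Let $\tau(M)$ be the largest dimension of a trivial section. This quantity is
subadditive in short exact sequences, and it does not decrease on restriction
to a subgroup. We may thus assume that $T$ is transitive on the summands, that
$\ell=m$, and that $m$ is large. For a prime $q$, let $m_q$ be the $q$-part
of~$m$. All orbits of a Sylow $q$-subgroup $Q$ of $T$ on the summands have
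length divisible by~$m_q$.

Put $y=\sqrt{\log m}$. Suppose that $m_q\geq y$ for some $q\neq p$. By
Maschke's theorem, $\tau(M)$ is then at most the dimension of the fixed space
of $Q$, which is at most $\dim M/y$.

Otherwise $m/m_p\leq y^y\leq\sqrt m$. Take $q=p$. A $p$-group has only trivial
composition factors on an $\F_p$-module. Hence $M$ has a $Q$-filtration whose
factors are permutation modules $\F_p\Omega$, with $Q$ transitive on $\Omega$
and $|\Omega|=p^k\geq\sqrt m$. As $p\sqrt k\geq\sqrt{k\log p}\geq y/\sqrt2$,
it suffices to show that $\tau(\F_p\Omega)=O(p^{k-1}/\sqrt k)$.

Fix $\omega\in\Omega$ and a chain $Q_\omega=Q_0<Q_1<\dots<Q_k=Q$ with steps of
index~$p$. Choose $g_i\in Q_i\setminus Q_{i-1}$. We identify
$e\in\{0,\dots,p-1\}^k$ with the point $\omega g_1^{e_1}\cdots g_k^{e_k}$, and
order $\Omega$ lexicographically, with $e_k$ most significant.

We claim that, whenever $e\leq e'$ componentwise, some $g\in Q$ maps $e$ to
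$e'$ and maps all points preceding $e$ to points preceding~$e'$. By induction
on $k$ there is $h\in Q_{k-1}$ with this property on $\Delta=\omega Q_{k-1}$,
for the tuples with the last entries removed. The normal subgroup $Q_{k-1}$ of
$Q$ stabilizes each set $\Delta g_k^j$. Therefore $g=g_k^{-e_k}hg_k^{e_k'}$
maps $\Delta g_k^j$ to $\Delta g_k^{j+e_k'-e_k}$, and it has the required
property.

Call the last point in the support of a non-zero vector its \emph{height}. The
number of heights occurring in a subspace equals its dimension. Let $U'/U$ be
a trivial section of $\F_p\Omega$. Suppose that $v\in U'$ has height $e$ and
that $e'\neq e$ is componentwise at least~$e$. With $g$ as in the claim,
$vg-v$ lies in $U$ and has height~$e'$. So the heights that occur in $U'$ but
not in $U$ form an antichain, and (Q6) applies.
\end{proof}

\subsection{Layers in wreath products}\label{subsec:layers}
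Let $n=mr$ with $r\geq2$, let $R\leq\Sym(r)$ be primitive, and let
$S\leq\Sym(m)$ be transitive. The group $W=R\wr S$ acts on $m$ blocks of
size~$r$ and has base group $B=R^m$. We call $G\leq W$ \emph{large} if $G$
maps onto $S$ and the stabilizer in $G$ of each block induces $R$ on that
block. Large subgroups are transitive. Conversely, by choosing a system of
minimal blocks one sees that every transitive subgroup of $\Sym(n)$ is
conjugate to a large subgroup of some such~$W$. We allow $m=1$.

Fix a chief series $R=N_0>N_1>\dots>N_h=1$, and put $X_j=N_{j-1}/N_j$ and
$B_j=N_j^m\trianglelefteq W$. Let $\alpha(R)$ be the sum of the numbers
$\log|X_j|$ over the abelian factors~$X_j$. Then
\begin{equation}\label{eq:primitive}
 h,\ d(R),\ \alpha(R)=O(\sqrt r\log r),\qquad
 (1+\alpha(R))\log|R|=O(r^2).
\end{equation}
Indeed, if $R\geq\Alt(r)$, then $h$, $d(R)$, and $\alpha(R)$ are bounded.
Otherwise they are at most $\log|R|$, which is $O(\sqrt r\log r)$ by~(Q2).

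\begin{dfn}\label{dfn:layer}
The \emph{$j$-th layer} of a subgroup $L\leq W$ is
\[
 L^{[j]}=(L\cap B_{j-1})B_j/B_j\leq X_j^m.
\]
We say that a layer is of \emph{non-abelian type} if $X_j$ is non-abelian.
\end{dfn}

\begin{exm}
For $R=\Sym(5)$ there are two layers, a subgroup of $\F_2^m$ and a subgroup of
$\Alt(5)^m$, and $\alpha(R)=1$.
\end{exm}

\begin{lem}\label{lem:nonabelian}
Let $G$ be large. Every layer $G^{[j]}$ of non-abelian type is trivial or is
its own normalizer in $X_j^m$. It is generated by $O(\log n)$ elements.
\end{lem}

\begin{proof}
The projection of $G\cap B_{j-1}$ to a coordinate is normal in $R$, and by
transitivity it is the same for all coordinates. So $G^{[j]}$ is trivial or
projects onto $X_j$ in every coordinate. We have $X_j\cong Y^a$ with $Y$
simple and $a\leq\log|R|\leq r^2$. Now apply Lemma~\ref{lem:subdirect}.
\end{proof}

\begin{lem}\label{lem:start}
Every large $G\leq W$ has a transitive subgroup $K_0$ such that
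\begin{enumerate}
\item $d(K_0)=O(\sqrt n\log^2n)$;
\item $K_0$ and $G$ have the same layers of non-abelian type;
\item $\log|G:K_0|=O(m(1+\alpha(R)))$ and $\log|W:K_0|=O(m\log|R|)$.
\end{enumerate}
\end{lem}

\begin{proof}
We construct $K_0$ recursively. If $m=1$, put $S_0=1$. Otherwise $S$ is
conjugate to a large subgroup of a wreath product of degree $m$, and we let
$S_0\leq S$ be the subgroup given by the construction. Let $K_0$ be generated
by lifts to $G$ of the generators of~$S_0$, by $d(R)$ elements of $G$ that
stabilize the first block and generate $R$ on it, and by lifts to
$G\cap B_{j-1}$ of $O(\log n)$ generators of each layer $G^{[j]}$ of
non-abelian type. Then $K_0$ is transitive and satisfies~(2). Moreover,
\begin{equation}\label{eq:index}
 |G:K_0|\leq|S:S_0|\,2^{m\alpha(R)},\qquad |W:K_0|\leq|S:S_0|\,|R|^m.
\end{equation}

Let $r=r_1,r_2,\dots$ be the block sizes met in the recursion, so that
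$\prod_ir_i=n$. By \eqref{eq:primitive} the total number of generators is
$O(\log n\sum_i\sqrt{r_i}\log r_i)$, which gives~(1). By \eqref{eq:primitive}
and \eqref{eq:index}, a step of the recursion in degree $n'$ adds $O(n')$ to
the logarithm of the index. The degree at least halves at each step, so
$\log|S:S_0|=O(m)$. Now (3) follows from~\eqref{eq:index}.
\end{proof}

\subsection{Lifting a generator through the layers}
The following proposition bounds the price of a single generator, once a
saturated subgroup is known. Note that $W$ acts on each $X_j^m=B_{j-1}/B_j$ by
conjugation.

\begin{pro}\label{pro:cosets}
Assume that $n\geq16$ and $m\geq\sqrt n$. Let $K_0\leq K\leq W$, where $K_0$
is transitive and $d(K_0)=O(\sqrt n\log^2n)$. Assume that each layer $K^{[j]}$
of non-abelian type is trivial or is its own normalizer in~$X_j^m$. Given
$s\in S$, consider the elements $x\in Bs$ that normalize all these layers and
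satisfy
\[
 |K_0:K_0\cap K^x|\leq n^{1/4}.
\]
These elements lie in at most $2^{O(n/\sqrt{\log n})}$ cosets~$Kx$.
\end{pro}

\begin{proof}
A subgroup of $K_0$ of index at most $n^{1/4}$ is a point stabilizer in an
action on at most $n^{1/4}$ points. So there are $2^{O(n^{3/4}\log^3n)}$ such
subgroups, and it suffices to treat one of them, say~$T$. Its orbits on the
blocks have length at least $m/n^{1/4}\geq n^{1/4}$.

Let $\mcY$ be the set of those $x\in Bs$ that normalize the layers of $K$ of
non-abelian type and satisfy $T\leq K^x$. This set is stable under left
multiplication by $K\cap B$. For $x\in\mcY$ and $0\leq j\leq h$, call the
coset $(K\cap B)B_jx$ the \emph{$j$-class} of~$x$. There is at most one
$0$-class, and the $h$-class of $x$ lies in~$Kx$.

Fix $x\in\mcY$ and $j\geq1$. We bound the number of $j$-classes within the
$(j-1)$-class of~$x$. Each of them contains an element $xy\in\mcY$ with
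$y\in B_{j-1}$. Let $\bar y$ be the image of $y$ in $X_j^m$, and put
$U=(K^x)^{[j]}$. The $j$-class of $xy$ depends only on the coset~$U\bar y$.
The group $T$ normalizes $U$, as $T\leq K^x$. Since also $T\leq K^{xy}$, we
have
\begin{equation}\label{eq:absorb}
 yty^{-1}t^{-1}\in K^x\cap B_{j-1}\qquad\text{for all }t\in T.
\end{equation}
There are three cases.
\begin{enumerate}
\item If $X_j$ is abelian, then \eqref{eq:absorb} says that $U\bar y$ is a
fixed point of $T$ on $X_j^m/U$. By Lemma~\ref{lem:fixed} there are at most
$|X_j|^{O(m/\sqrt{\log n})}$ possibilities.
\item If $X_j$ is non-abelian and $K^{[j]}=1$, then $U=1$, and $T$ fixes
$\bar y$ by~\eqref{eq:absorb}. So $\bar y$ is determined by one coordinate
from each orbit of $T$. There are at most $|X_j|^{m/n^{1/4}}$ possibilities.
\item If $X_j$ is non-abelian and $K^{[j]}\neq1$, then both $x$ and $xy$
normalize~$K^{[j]}$. Hence $\bar y\in K^{[j]}=U$, and there is just one
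possibility.
\end{enumerate}
Multiplying over $j$, we find that the logarithm of the number of $h$-classes
is
\[
 O\!\left(\frac{m\,\alpha(R)}{\sqrt{\log n}}+\frac{m\log|R|}{n^{1/4}}\right).
\]
This is $O(n/\sqrt{\log n})$, because $m\alpha(R)=O(n)$ and
$m\log|R|\leq n\log n$.
\end{proof}

\subsection{The order of magnitude of $\log\tr(n)$}

\begin{thm}\label{thm:transitive}
There is a constant $c$ such that $\tr(n)\leq2^{c\,n^2/\log n}$ for all
$n\geq2$.
\end{thm}

\begin{proof}
We may assume that $n\geq16$. We first show that each group $W=R\wr S$ of
degree $n$ has at most $2^{O(n^2/\log n)}$ large subgroups. Let $G$ be one of
them, and choose $K_0$ as in Lemma~\ref{lem:start}.

Suppose that $m<\sqrt n$. Then
$\log|G:K_0|=O(m\sqrt r\log r)=O(n^{3/4}\log n)$, so that
$d(G)=O(n^{3/4}\log n)$. There are $2^{O(n^{7/4}\log^2n)}$ such groups.

Suppose now that $m\geq\sqrt n$. There are $2^{O(n^{3/2}\log^3n)}$
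possibilities for~$K_0$. Lemma~\ref{lem:saturation} with $C=\frac14\log n$
provides a $C$-saturated subgroup $K=\gen{K_0,y_1,\dots,y_u}$ of $G$ with
$u=O(m(1+\alpha(R))/\log n)$. It is determined by $K_0$ and the cosets
$K_0y_i$ in~$W$. By Lemma~\ref{lem:start}(3) and \eqref{eq:primitive}, the
logarithm of the number of possibilities for these cosets is
\[
 O\!\left(\frac{m^2(1+\alpha(R))\log|R|}{\log n}\right)
 =O\!\left(\frac{n^2}{\log n}\right).
\]

By (Q1) there is $d=O(n/\sqrt{\log n})$ such that all transitive groups of
degree $n$ are generated by $d$ elements. This applies to $W$, so we may fix
generators $s_1,\dots,s_d$ of $S$, independently of~$G$. By (Q5) there are
generators $x_1,\dots,x_d$ of $G$ with $x_i\in Bs_i$. The group $G$ is
determined by $K$ and the cosets~$Kx_i$.

The layers of non-abelian type of $K$ are those of~$G$. So they are normalized
by the $x_i$, and Lemma~\ref{lem:nonabelian} applies to them. Moreover,
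$|K_0:K_0\cap K^{x_i}|\leq n^{1/4}$ by Lemma~\ref{lem:saturation}(2). Thus
Proposition~\ref{pro:cosets} leaves
\[
 \left(2^{O(n/\sqrt{\log n})}\right)^d=2^{O(n^2/\log n)}
\]
possibilities for the cosets $Kx_1,\dots,Kx_d$. This proves the claim about
large subgroups.

An arbitrary transitive subgroup of $\Sym(n)$ is specified by $r$, $R$, $S$, a
large subgroup of $R\wr S$, and a conjugating permutation. By
\eqref{eq:primitive} there are $2^{O(n^{3/2}\log^2n)}$ choices for~$R$, and
there are $\tr(n/r)$ choices for~$S$. Therefore
\[
 \log\tr(n)\leq\max_{m\leq n/2}\log\tr(m)+O(n^2/\log n),
\]
and the theorem follows by iteration.
\end{proof}

For completeness we include the argument for the matching lower bound; cf.\
\cite{PyberPerm}.

\begin{cor}\label{cor:transitive}
As $n$ runs through the powers of two, $\log\tr(n)=\Theta(n^2/\log n)$. The
number of transitive groups of degree at most $n$, up to permutation
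isomorphism, is $2^{\Theta(n^2/\log n)}$ as $n\to\infty$.
\end{cor}

\begin{proof}
Let $n=2^{k+1}$ with $k\geq1$, and let $E$ be elementary abelian of order
$2^k$, acting regularly. The base group of $\Sym(2)\wr E$ is the group algebra
$\F_2E$. Let $I$ be its augmentation ideal and put $j=\lfloor k/2\rfloor$.
Every subspace $U$ with $I^{j+1}\leq U\leq I^j$ is a non-zero submodule, so
$U\rtimes E$ is transitive. Since
$\dim I^j/I^{j+1}=\binom kj=\Theta(n/\sqrt{\log n})$,
Lemma~\ref{lem:abelian} gives the lower bound for $\tr(n)$. A conjugacy class
of subgroups of $\Sym(n)$ has at most $n!$ members, and the second claim
follows.
\end{proof}

\section{Subgroups and abelian sections}\label{sec:sections}

The goal of this section is Theorem~\ref{thm:sections}. Either scale of
Section~\ref{subsec:saturated} may be used, and no constant depends on~$b$.
The classification of finite simple groups is not needed here.

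\subsection{Overview of the proof of Theorem~\ref{thm:sections}}
Let $H\leq G$. We record a saturated subgroup of $H$ and replace it by a
nearby normal subgroup $D$ of $H$ (Lemma~\ref{lem:normal}). In $H/D$, the
elements of a subgroup of bounded index have conjugacy classes of bounded size
(Lemma~\ref{lem:classes}). By recording a few centralizers, we shrink the
ambient group $N_G(D)/D$ until the classes are bounded there as well. A last
bounded adjustment makes what is left of $H$ central
(Lemma~\ref{lem:centre}). In this way most of $H$ is placed in an abelian
section that depends only on the recorded data.

\subsection{Normal subgroups near saturated subgroups}
We need a version of the theorem of Schlichting \cite{Schlichting} and Bergman
and Lenstra \cite{BL} that is uniform on both scales. The proof adapts
Wagner's argument~\cite{Wagner}.

\begin{lem}\label{lem:normal}
For each $C\in\N$ there is $c_1=c_1(C)\in\N$ with the following property. If
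$K$ is $C$-saturated in $H$, then there are an intersection $L$ of $K$ with at
most $c_1$ of its $H$-conjugates and a normal subgroup $D\geq L$ of $H$ such
that $\nm{K:L}\leq c_1$ and $\nm{D:L}\leq c_1$.
\end{lem}

\begin{proof}
Let $\mcF$ be the set of $H$-conjugates of~$K$. For $L\leq H$ put
\[
 \mu(L)=\max_{F\in\mcF}|L:L\cap F|=\max_{F\in\mcF}|LF|/|K|,
\]
let $\mcF(L)$ be the set of those $F$ that attain the maximum, and define
\[
 D(L)=\{h\in H\mid hLF=LF\text{ for all }F\in\mcF(L)\}.
\]
This is a subgroup containing $L$, and it is contained in $LF$ for every
$F\in\mcF(L)$. For $x\in H$ we have $\mu(L^x)=\mu(L)$ and $D(L^x)=D(L)^x$. If
$L\leq K$, then $\mu(L)\leq b^C$ by Lemma~\ref{lem:saturation}(2), and so
$\nm{D(L)}\leq\nm{K}+C$.

Let $L'\leq L$. Then $\mu(L')\leq\mu(L)$. If equality holds, then each
$F\in\mcF(L')$ satisfies $L'F=LF$ and lies in $\mcF(L)$, whence
$D(L)\leq D(L')$.

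Start with $L_0=K$. If $D(L_i)$ is not normal in $H$, choose $x\in H$ that does
not normalize it, and put $L_{i+1}=L_i\cap L_i^x$. By the previous paragraph,
either $\mu(L_{i+1})<\mu(L_i)$, or $D(L_{i+1})$ contains both $D(L_i)$ and
$D(L_i)^x$ and is therefore strictly larger than~$D(L_i)$.

The group $L_i$ is an intersection of at most $2^i$ members of $\mcF$, one of
which is~$K$. Hence $\nm{K:L_i}\leq2^iC$, and
\[
 \nm{K}-2^iC\leq\nm{D(L_i)}\leq\nm{K}+C.
\]
By (S1), at most $(2^i+1)C$ consecutive steps can follow step $i$ without a
decrease of~$\mu$. By (S2), $\mu$ decreases at most $2^C$ times. So the
process stops at a step $i$ that is bounded in terms of~$C$. Take $L=L_i$ and
$D=D(L_i)$.
\end{proof}

\subsection{Bounded conjugacy classes}
The next lemma is in the spirit of the results of \cite{CDR} on groups whose
subgroups are all commensurable with normal subgroups.

\begin{lem}\label{lem:classes}
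For each $C\in\N$ there is $c_2=c_2(C)\in\N$ with the following property. If
the trivial subgroup is $C$-saturated in $H$, then $H$ has a subgroup $H_1$
with $\nm{H:H_1}\leq c_2$ whose elements have at most $b^{c_2}$ conjugates
in~$H$.
\end{lem}

\begin{proof}
Put $c=c_1(2C)$, $t=c+1$, and $k=2Ct+c$. Let $\Gamma\leq H$ be generated by
$t$ elements. By Lemma~\ref{lem:saturation} it lies in a $2C$-saturated
subgroup $K=\gen{\Gamma,y_1,\dots,y_u}$ with $2Cu\leq\nm{K}\leq C(t+u)$. Thus
$u\leq t$ and $\nm{K}\leq2Ct$. Lemma~\ref{lem:normal} now yields
$D_\Gamma\trianglelefteq H$ such that
\begin{equation}\label{eq:DGamma}
 \nm{D_\Gamma}\leq k,\qquad \nm{\Gamma:\Gamma\cap D_\Gamma}\leq c<t.
\end{equation}

For $g\in H$ put $\nu(g)=\nm{\gen{g^H}}$. Then $\nu(gg')\leq\nu(g)+\nu(g')$.
Let $k_i=3^ik$, so that $k_i=k+2(k_0+\dots+k_{i-1})$. Suppose that for each
$i\in\{0,\dots,t-1\}$ there is $g_i$ with $k_i<\nu(g_i)\leq2k_i$. Put
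$\Gamma=\gen{g_0,\dots,g_{t-1}}$. The normal subgroup
$D_\Gamma\gen{g_0^H}\cdots\gen{g_{i-1}^H}$ has order at most $b^{k_i}$, so it
does not contain~$g_i$. Adjoining $g_0,\dots,g_{t-1}$ in turn to
$\Gamma\cap D_\Gamma$ therefore enlarges this group $t$ times, contrary
to~\eqref{eq:DGamma}.

Hence there is $i<t$ such that $\nu$ takes no value in $(k_i,2k_i]$. The set
$H_1=\{g\in H\mid\nu(g)\leq k_i\}$ is then a normal subgroup, and its elements
have at most $b^{k_i}$ conjugates. It contains all the groups~$D_\Gamma$. So
every subgroup of $H/H_1$ generated by $t$ elements has order at most~$b^c$.
Since $t>c$, property (S1) forces $H/H_1$ itself to be generated by $t$
elements. Thus $\nm{H:H_1}\leq c$.
\end{proof}

\subsection{Passing to a centre}
The idea of working with a conjugacy class of maximal size goes back to
B.~H.~Neumann \cite{Neumann}; see \cite{DS} for a related statement about
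commuting probabilities. For us it is essential that the section obtained
belongs to a short list.

\begin{lem}\label{lem:centre}
Let $W$ be a group and $C\in\N$. There is a list of at most $|W|^{2^C}$ pairs
$(V,Z)$, with $Z\trianglelefteq V\leq W$ and $\nm{W:V},\nm{Z}\leq C2^C$, that
has the following property. If $H\leq W$ and every element of $H$ has at most
$b^C$ conjugates in $W$, then $[H\cap V,V]\leq Z$ for some pair on the list.
\end{lem}

\begin{proof}
For $g\in W$ put $V(g)=C_W(g)$ and
\[
 Y(g)=\gen{yy'^{-1}\mid y,y'\in g^W}\trianglelefteq W.
\]
Let $Z(g)=Y(g)\cap V(g)$ if $|Y(g)|\leq|g^W|$, and let $Z(g)=1$ otherwise. A
\emph{step} replaces $W$ by $V(g)/Z(g)$, for some $g$ with at most $b^C$
conjugates. The choice $g=1$ changes nothing. Our list consists of the
sections $V/Z$ of $W$ that can be reached in $2^C$ steps. It satisfies the
stated bounds.

Given $H$, let $\beta$ be the largest size of a class $h^W$ with $h\in H$.
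Suppose that $\beta>1$ and that the maximum is attained at $g\in H$. Write
$V$, $Y$, $Z$ for $V(g)$, $Y(g)$, $Z(g)$. We claim that the image of every
$h\in H\cap V$ has fewer than $\beta$ conjugates in~$V/Z$.

This is clear unless $|h^V|=\beta$. In that case $h^V=h^W$. Since $V$ is the
stabilizer of $g$, the group $W$ is transitive on $h^W\times g^W$. Therefore
$h^Wg^W=(hg)^W$, and this set has at most $\beta$ elements because $hg\in H$.
It follows that the sets $h^Wy$, for $y\in g^W$, all coincide. So $h^WY=h^W$.
In particular $hY\subseteq h^W$, and $|Y|\leq\beta$. Also $Y$ contains
$g^Wg^{-1}$, so $|Y|=\beta$ and $h^W=hY$. Thus $Z=Y\cap V$ and
$h^V\subseteq hZ$. The image of $h$ is central in $V/Z$, which proves the
claim.

Now repeat the step with the subgroup $(H\cap V)Z/Z$ of~$V/Z$. By (S2) we
reach $\beta=1$ after at most $2^C$ steps.
\end{proof}

\subsection{Comparing $\sigma$ with $\sab$}

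\begin{thm}\label{thm:sections}
For every $\epsilon>0$ there is a constant $c(\epsilon)$ such that every
finite group $G$ satisfies
\[
 \sab(G)\leq\sigma(G)\leq|G|^{\epsilon\log_b|G|+c(\epsilon)}\,\sab(G)
\]
with $b=2$. If $G$ is a $p$-group, then the same holds with $b=p$.
\end{thm}

\begin{proof}
Put $N=\nm{G}$, $C=\lceil1/\epsilon\rceil$, and
\[
 c_1=c_1(C),\qquad c_2=c_2(C+c_1),\qquad C'=Cc_2,\qquad c_3=C'2^{C'}.
\]
We describe an arbitrary subgroup $H\leq G$ in five stages, counting the
possibilities at each.

(1) By Lemma~\ref{lem:saturation}, $H$ has a $C$-saturated subgroup $K$ with
$d(K)\leq\epsilon N$. Let $L$ and $D$ be as in Lemma~\ref{lem:normal}. The
group $D$ is determined by generators of $K$, by $c_1$ conjugating elements,
and by $c_1$ elements that generate $D$ together with~$L$. So there are at
most $|G|^{\epsilon N+2c_1}$ possibilities for~$D$. It remains to describe the
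subgroup $\bar H=H/D$ of $W_0=N_G(D)/D$.

(2) For $x_1,\dots,x_t\in H$, the image of $\gen{x_1,\dots,x_t}$ in $\bar H$
has order at most $|\gen{K,x_1,\dots,x_t}:L|\leq b^{Ct+c_1}$. Hence the
trivial subgroup is $(C+c_1)$-saturated in~$\bar H$. Let $H_1\leq\bar H$ be as
in Lemma~\ref{lem:classes}. Nothing is recorded at this stage.

(3) As long as some $h\in H_1\cap W_i$ has more than $b^{C'}$ conjugates in
$W_i$, put $W_{i+1}=C_{W_i}(h)$. This process stops after at most $N/C'$
steps, at a group~$W$. There are at most $|G|^{\epsilon N}$ possibilities
for~$W$. Each of the chosen elements has at most $b^{c_2}$ conjugates in
$\bar H$, so $H_2=H_1\cap W$ satisfies
\[
 \nm{H_1:H_2}\leq c_2N/C'\leq\epsilon N.
\]
Every element of $H_2$ has at most $b^{C'}$ conjugates in~$W$.

(4) Lemma~\ref{lem:centre}, applied to $W$ and $C'$, provides one of at most
$|G|^{c_3}$ pairs $(V,Z)$ such that $H_3=H_2\cap V$ maps into the centre of
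$V/Z$. This centre is an abelian section of~$G$. So there are at most
$\sab(G)$ possibilities for $H_3Z/Z$.

(5) By Lemma~\ref{lem:lifts}, the group $H_3Z$ leaves at most
$|Z|^{\nm{Z}+N}\leq|G|^{2c_3}$ possibilities for~$H_3$. Finally,
$\nm{\bar H:H_3}\leq c_2+\epsilon N+c_3$, so $\bar H$ is generated by $H_3$
and at most that many further elements.

Altogether,
$\sigma(G)\leq|G|^{3\epsilon N+2c_1+c_2+4c_3}\,\sab(G)$. Replace $\epsilon$ by
$\epsilon/3$.
\end{proof}

Together with Lemma~\ref{lem:abelian}, the theorem gives a formula for
$p$-groups.

\begin{cor}\label{cor:pgroups}
If $P$ has order $p^N$, then
\[
 \log_p\sigma(P)=\frac14\max_\lambda\sum_{k\geq1}(\lambda_k')^2+o(N^2)
\]
as $N\to\infty$, uniformly in $p$ and~$P$. Here $\lambda$ ranges over the
types of the abelian sections of~$P$.
\end{cor}

\section{The classical groups}\label{sec:classical}

We now evaluate the right-hand side of Corollary~\ref{cor:pgroups} for Sylow
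subgroups of classical groups, and pass from there to all subgroups. For the
standard facts on these groups that we use, see \cite[Chap.~2]{KL}.

Let $G$ be a finite simple linear, unitary, symplectic, or orthogonal group
whose natural module has dimension~$n$. It is the central quotient of a matrix
group $\widehat G\leq\GL_n(k)$, namely one of $\mathrm{SL}_n(q)$,
$\mathrm{SU}_n(q)$, $\mathrm{Sp}_n(q)$, or an orthogonal group
$\Omega_n(q)$ or $\Omega^\pm_n(q)$. Here $q=p^f$, and $q$ is odd for
orthogonal groups of odd dimension. We have $|k|=q^2$ in the unitary case and
$|k|=q$ otherwise. Put $\kappa=1$ in the linear and unitary cases and
$\kappa=1/2$ in the others. Then
\begin{equation}\label{eq:order}
 \log_q|G|=\kappa n^2+O(n).
\end{equation}

\subsection{Abelian sections of unipotent subgroups}
Patterson \cite{Patterson} bounded the number of generators of a $p$-subgroup
of $\GL_n(p)$ by $n^2/4$. We require a bound for the order of the
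abelianization, in all classical types.

\begin{pro}\label{pro:unipotent}
Every $p$-subgroup $H$ of $\widehat G$ satisfies
$|H:H'|\leq q^{\kappa n^2/4+O(n)}$.
\end{pro}

\begin{proof}
In the linear case we may assume that $H$ is upper unitriangular, and we put
$\omega_i=2^i$ for $1\leq i\leq n$.

In the other cases $H$ preserves a non-degenerate sesquilinear form
$(\cdot,\cdot)$. For orthogonal groups in characteristic two we use the
associated symplectic form. By adding an orthogonal summand of dimension at
most two, we may assume that $n=2m$ and that the form is hyperbolic. Put
$i^*=n+1-i$ and choose a basis such that $(e_i,e_j)\neq0$ if and only if
$j=i^*$. The upper unitriangular isometries form a Sylow $p$-subgroup of the
isometry group, so we may again assume that $H$ is upper unitriangular. For
$1\leq a\leq m$ put $\omega_{m+a}=5^a$ and $\omega_{m+1-a}=-5^a$.

Give the matrix position $(i,j)$, where $i<j$, the \emph{weight}
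$\omega_j-\omega_i\in\N$. In the linear case all weights are distinct. In the
other cases the only coincidences are those between $(i,j)$ and $(j^*,i^*)$.
Let $\mfn_w$ be the space of strictly upper triangular matrices supported in
weights at least~$w$. Then $\mfn_w\mfn_{w'}\subseteq\mfn_{w+w'}$. For
$X\in\mfn_w$ and $Y\in\mfn_{w'}$, with $w,w'\geq1$, it follows that
\begin{equation}\label{eq:bracket}
 [1+X,1+Y]\equiv1+XY-YX\pmod{\mfn_{w+w'+1}}.
\end{equation}

For $L\leq H$ and a position $(i,j)$ of weight $w$, let $L_{ij}$ be the set of
$(i,j)$-entries of the elements of $L\cap(1+\mfn_w)$. It is an additive
subgroup of~$k$. If $1+X\in1+\mfn_w$ is an isometry, then
$(Xe_j,Xe_{i^*})=0$ for reasons of weight, and hence
$(Xe_j,e_{i^*})+(e_j,Xe_{i^*})=0$. So the entries $X_{ij}$ and $X_{j^*i^*}$
determine each other. In all cases, therefore,
\begin{equation}\label{eq:graded}
 |L\cap(1+\mfn_w):L\cap(1+\mfn_{w+1})|=|L_{ij}|.
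\end{equation}

Call $(i,j)$ \emph{regular} if we are in the linear case or if $j\neq i^*$.
Let $i<j<l$ with $(i,l)$ regular, and let $X\in\mfn_{\omega_j-\omega_i}$ and
$Y\in\mfn_{\omega_l-\omega_j}$. Comparing weights gives
$(XY)_{il}=X_{ij}Y_{jl}$. A non-zero term $Y_{ih}X_{hl}$ of $(YX)_{il}$ would
require $(i,h)$ to have the same weight as $(j,l)$. This is impossible in the
linear case, and it forces $i=l^*$ in the others. So $(YX)_{il}=0$, and
\eqref{eq:bracket} shows that
\begin{equation}\label{eq:product}
 H_{ij}H_{jl}\subseteq(H')_{il}.
\end{equation}

For each integer $\theta$ with $1\leq\theta\leq\log_p|k|$, form a graph on
$\{1,\dots,n\}$ whose edges are the regular positions $(i,j)$ with
\[
 |(H')_{ij}|<p^\theta\leq|H_{ij}|.
\]
Suppose that $i<j<l$ is a triangle in this graph. Then $H_{jl}\neq0$, so
\eqref{eq:product} gives $|(H')_{il}|\geq|H_{ij}|\geq p^\theta$, a
contradiction. By Mantel's theorem, a graph on $n$ vertices without triangles
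has at most $n^2/4$ edges. Summing over $\theta$, we obtain
\[
 \prod_{(i,j)\text{ regular}}|H_{ij}:(H')_{ij}|\leq|k|^{n^2/4}.
\]
In the linear case the left-hand side is $|H:H'|$, by~\eqref{eq:graded}. In
the other cases it counts each weight of a regular position twice, and there
are $n/2$ further weights. Hence $|H:H'|\leq|k|^{n^2/8+n/2}$ in these cases.
\end{proof}

\subsection{The number of subgroups}

\begin{thm}\label{thm:classical}
Let $G$ be a finite simple classical group in characteristic $p$ whose natural
module has dimension~$n$. Then
\[
 \log_p\sigma(G)=\left(\tfrac1{64}+o(1)\right)(\log_p|G|)^2
\]
as $n\to\infty$, uniformly in the field.
\end{thm}

\begin{proof}
Put $a=\kappa n^2f/4$. By \eqref{eq:order} we have to show that
$\log_p\sigma(G)=(\frac14+o(1))a^2$.

The group $\widehat G$ contains an elementary abelian subgroup of order
$p^{a-O(nf)}$. In the linear case take the matrices that act trivially on a
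subspace of dimension $\lfloor n/2\rfloor$ and on the quotient by it. In the
other cases take the elements of $\widehat G$ that act trivially on $V/U$ and
on $U^\perp$, where $U$ is a maximal totally singular subspace of the natural
module~$V$. This subgroup embeds in $G$, as the centre of $\widehat G$ has
order prime to~$p$. The lower bound now follows from Lemma~\ref{lem:abelian}.

For the upper bound, let $P$ be a Sylow $p$-subgroup of $\widehat G$, and let
$H\leq\widehat G$. The action of $H$ on the direct sum of its composition
factors on the natural module is completely reducible, and its kernel is a
$p$-group. By (Q3), $H$ is generated by a conjugate of a subgroup of $P$ and
at most $3n/2$ further elements. Therefore
\[
 \log_p\sigma(G)\leq\log_p\sigma(\widehat G)\leq\log_p\sigma(P)+O(n^3f).
\]
By Proposition~\ref{pro:unipotent}, every abelian section of $P$ has order at
most $p^{a+O(nf)}$. Since $\log_p|P|=O(a)$, Corollary~\ref{cor:pgroups} gives
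$\log_p\sigma(P)\leq(\frac14+o(1))a^2$. Finally, $n^3f=o(a^2)$.
\end{proof}

\begin{rem}
The constants $c(\epsilon)$ produced by the proof of
Theorem~\ref{thm:sections} grow extremely fast, so we obtain no useful rate of
convergence in Theorem~\ref{thm:classical}. Likewise,
Corollary~\ref{cor:transitive} determines the order of magnitude of
$\log\tr(n)$ along the powers of two, but not a leading constant.
\end{rem}

\end{document}
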